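\documentclass[12pt,leqno]{amsart}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=*,itemsep=3pt}

\title[Unimodular covers of cones and zonotopes]{Unimodular covers of cones and zonotopes with bounds independent of the dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

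\begin{document}
\begin{abstract}
We first prove that a simplicial cone of any dimension is covered by unimodular cones whose generators lie in $9/2$ times its fundamental parallelepiped.
We then show that every lattice zonotope whose edges have lattice length at least five has a unimodular cover.
More generally, a Minkowski sum $k_1P_1+\cdots+k_sP_s$ of dilated lattice polytopes has a unimodular cover whenever $k_i\ge\frac92\dim P_i$ for all $i$.
This answers, up to an absolute constant, a question going back to Seb\H{o} and a question of Codenotti and Santos.
The best factors known before grow linearly with the dimension.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:introduction}

Let $\sigma\subset\R^d$ be a $d$-dimensional rational simplicial cone with primitive ray generators $a_1,\ldots,a_d\in\Z^d$. The monoid $\sigma\cap\Z^d$ is generated by the lattice points of the \emph{fundamental parallelepiped}
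\[
\Pi_\sigma=\{t_1a_1+\cdots+t_da_d\mid 0\le t_i\le1\}.
\]
For the same reason, every lattice parallelepiped, and hence every lattice zonotope, is normal. Neither fact involves the dimension. Unimodular covers are much harder to obtain, because every real point must then be expressed by means of a single lattice basis. The following two questions are open.
\begin{enumerate}[label=\textup{(\Alph*)}]
\item Is $\sigma$ covered by unimodular cones with generators in $\Pi_\sigma$?
\item Does every lattice parallelepiped have a unimodular cover?
\end{enumerate}
By a recent theorem of Oertel and Wengiel \cite{OW}, both answers become affirmative after a dilation by the factor $2d$. To our knowledge, it was not known whether any factor independent of $d$ suffices. We show that a small one does.

\begin{theorem}\label{thm:cone}
In every dimension, a full-dimensional rational simplicial cone $\sigma$ is a union of unimodular cones whose generators lie in $\frac92\Pi_\sigma$.
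\end{theorem}

In toric geometry, this is a local uniformization theorem with bounded multiplicities.

\begin{proposition}\label{prop:toric}
Let $X$ be a $\Q$-factorial affine toric variety of dimension $d$ over $\C$ with a torus invariant point, and let $D_1,\ldots,D_d$ be its invariant prime divisors. There are finitely many birational toric morphisms $f_j:\mathbb A^d\to X$ such that:
\begin{enumerate}
\item every valuation of $\C(X)/\C$ with a center on $X$ has a center on the source of some $f_j$;
\item all coefficients of all the $\Q$-divisors $f_j^*D_i$ are at most $9/2$.
\end{enumerate}
\end{proposition}

Our main result concerns polytopes. The dilation required of each summand depends only on the dimension of that summand. It depends neither on the number of summands nor on the ambient dimension.

\begin{theorem}\label{thm:main}
Let $P_1,\ldots,P_s\subset\R^n$ be lattice polytopes, and let $k_1,\ldots,k_s$ be positive integers with
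\[
k_i\ge\tfrac92\dim P_i\quad(1\le i\le s).
\]
Then $k_1P_1+\cdots+k_sP_s$ has a unimodular cover. In particular:
\begin{enumerate}
\item every lattice zonotope whose edges have lattice length at least five has a unimodular cover;
\item $kP$ has a unimodular cover for every lattice parallelepiped $P$ and every integer $k\ge5$.
\end{enumerate}
\end{theorem}

The linear dependence on $\dim P_i$ is necessary (see Remark~\ref{rem:sharp}).

To cover a given point $x$, we build a lattice basis by adding one coordinate at a time, as in \cite{OW}. Each new coordinate may force us to replace basis vectors by sums of basis vectors. If this is done freely, an old coordinate can grow at every later step. We prevent this by controlling the coefficients of $x$ as well as the vectors. All basis vectors except one have a small total coefficient, and so they can be lifted to the next coordinate without any correction. The remaining vector is treated inside a lattice of rank two. When the total coefficient of the others exceeds a fixed threshold, they absorb the exceptional vector. The next exceptional vector then vanishes in all the old coordinates. Thus each coordinate is affected by at most one absorption, and the bound does not deteriorate with the dimension.

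\subsection*{Historical background}
Seb\H{o} \cite{Sebo} proved that three-dimensional cones have unimodular triangulations by Hilbert basis elements, and conjectured that unimodular covers by such elements exist in all dimensions. Bruns and Gubeladze \cite{BG99} disproved this in dimension six. Question~(A) is a variant of a question in \cite[p.~453]{Sebo}; according to \cite[Section~1]{OW}, it was also posed by Henk and Weismantel. Question~(B) is \cite[Question~1.5]{CS}. Codenotti and Santos answered it affirmatively in dimension three. Its analogue for triangulations has a negative answer, by an example of Graham \cite{Graham}.

Bruns and Gubeladze \cite{BG02} showed that $kP$ has a unimodular cover once $k$ exceeds a number depending only on $d=\dim P$, and proved a similar result for cones. Von Thaden \cite{vT} made these bounds polynomial. Oertel and Wengiel \cite[Theorem~1.1 and Lemma~3.1]{OW} obtained the threshold $2d$ for polytopes, and generators $\sum t_ia_i$ with $\sum t_i\le2d-1$ for cones. Theorem~\ref{thm:cone} bounds each $t_i$ separately. For a single general polytope, their threshold is better than the one given by Theorem~\ref{thm:main}. For the weaker property of normality, a result with hypotheses on the individual summands is due to Higashitani \cite{Higashitani}.

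Our proof takes three things from \cite{OW}: the induction on the largest coordinate, the estimate used in the first stage of Lemma~\ref{lem:plane}, and the lifting argument in Case~2 of Proposition~\ref{prop:product}. The idea of projecting along a ray and lifting a basis already appears in \cite{BG02}. The new ingredients are Definition~\ref{def:frame} and Lemma~\ref{lem:absorption}.

\subsection*{Conventions}
Let $\Lambda\subset\R^d$ be a lattice of rank $d$. A cone is \emph{$\Lambda$-unimodular} if it is generated by a basis of $\Lambda$. A $d$-simplex is \emph{$\Lambda$-unimodular} if its vertices lie in $\Lambda$ and its edge vectors at a vertex form a basis of $\Lambda$. A \emph{unimodular cover} of a lattice polytope is an expression of it as a union of simplices that are unimodular for the lattice in its affine span.

We write $\norm{\cdot}$ for the maximum norm and $e_1,\ldots,e_d$ for the standard basis. Inequalities between vectors are meant coordinatewise. We put $\Delta_d=\conv(0,e_1,\ldots,e_d)$.

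\subsection*{Scope and verification}
We do not settle Questions~(A) and~(B) with the factor one, and we do not claim that $9/2$ is optimal. The proofs of Theorems~\ref{thm:cone} and~\ref{thm:main} are self-contained, including the arguments adapted from \cite{OW}. No computer calculation is used.

\subsection*{Organization}
Section~\ref{sec:plane} treats lattices of rank two. In Section~\ref{sec:frames}, we introduce frames and prove that they exist. Theorem~\ref{thm:cone} and Proposition~\ref{prop:toric} are deduced in Section~\ref{sec:cones}, and Theorem~\ref{thm:main} is proved in Section~\ref{sec:polytopes}.

\section{The planar construction}\label{sec:plane}
In this section, we express a point of the positive quadrant by means of a lattice basis so that one of the two coefficients is small.

\begin{lemma}\label{lem:plane}
Let $t\in\R$ and $0<\delta\le1$, and put $\Gamma=\Z(1,t)+\Z(0,\delta)$. Let $c=(\lambda,b)\in\R^2$ and $\tau>0$ satisfy $\tau<\lambda$ and $\tau\le b$. Then there is a basis $p,q\in\R^2_{\ge0}$ of $\Gamma$ such that:
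\begin{enumerate}
\item $c=\alpha p+\beta q$ with $0\le\alpha\le\tau$ and $\beta\ge0$;
\item $q\le c/\tau$ and $p\le c/\tau+q$;
\item $q_1\ge1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $g(u)=u_2-(b/\lambda)u_1$, so that $g(c)=0$. We call an ordered basis $(y,z)$ of $\Gamma$ \emph{admissible} if
\[
y_1\ge0,\quad z_1\ge1,\quad g(y)>0\ge g(z)>-1.
\]
In this case $y_2>0$. The vector $-g(z)y+g(y)z$ lies in the kernel of $g$ and has positive first coordinate. It is therefore a positive multiple of $c$, and we can write
\[
c=\alpha_yy+\alpha_zz\quad(\alpha_y,\alpha_z\ge0).
\]
A \emph{step} replaces $y$ by $y+z$ if $g(y+z)>0$, and replaces $z$ by $y+z$ otherwise. Since $g(y+z)>g(z)$, a step preserves admissibility.

After changing $t$ by an integral multiple of $\delta$, we may assume that $-\delta<g(1,t)\le0$. We start from the admissible basis $y=(0,\delta)$, $z=(1,t)$. Both vectors are at most $c/\tau$, because $\delta\le1\le b/\tau$, $1<\lambda/\tau$, and $t\le b/\lambda<b/\tau$. The first step, if there is one, replaces $y$. From then on we have $y_1\ge1$. Hence every step increases the integer $y_1+z_1$.

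\smallskip
\noindent\emph{First stage.}
We perform steps as long as $z_2<0$. During this stage $y_2$ does not increase, so that $y_2\le1\le b/\tau$. The inequalities $g(y)>0$, $g(z)>-1$, and $z_2<0$ give
\[
y_1<\frac\lambda b\,y_2\le\frac\lambda\tau,
\qquad
z_1=\frac\lambda b\bigl(z_2-g(z)\bigr)<\frac\lambda b\le\frac\lambda\tau .
\]
Thus $y,z\le c/\tau$ whenever $z_2<0$, and the stage ends after finitely many steps. Its last step, if there is one, replaces $z$ by $y+z$. At the end of the stage, we therefore have
\[
0\le y\le c/\tau,\qquad 0\le z\le c/\tau+y.
\]

Suppose that some coordinate of $z$ exceeds the corresponding coordinate of $c/\tau$. Then at least one step has been made, so that $y_1\ge1$. Moreover, $\alpha_zz\le c$ implies $\alpha_z<\tau$. Hence $p=z$ and $q=y$ have the required properties.

\smallskip
\noindent\emph{Second stage.}
We may now assume that $0\le y,z\le c/\tau$. We perform steps as long as both $\alpha_y$ and $\alpha_z$ exceed $\tau$. Before each such step, we have $\tau(y+z)\le c$. Thus the inequalities $0\le y,z\le c/\tau$ are preserved, and this stage is also finite.

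At its end, let $p$ be a basis vector whose coefficient is at most $\tau$, and let $q$ be the other one. Then (i) and (ii) hold. If $y_1\ge1$, then (iii) is clear. If $y_1=0$, then no step has been made and $\alpha_z=\lambda>\tau$. In this case $q=z$, and (iii) holds as well.
\end{proof}

\section{Frames and absorption}\label{sec:frames}
Throughout this section, $\Lambda\subset\R^d$ is a lattice containing $\Z^d$.

\subsection{Frames}
We begin with the data that will be carried through the induction.

\begin{definition}[Frames]\label{def:frame}
Let $x\in\R^d_{>0}$. A \emph{frame} for $x$ is a basis $w_1,\ldots,w_{d-1},v$ of $\Lambda$ contained in $[0,9/2]^d$ such that
\begin{equation}\label{eq:frame}
x=\sum_{i=1}^{d-1}\lambda_iw_i+\lambda v\quad(\lambda_i\ge0,\ \lambda\ge0)
\end{equation}
and the following conditions hold:
\begin{enumerate}
\item the \emph{weight} $W=\sum_{i=1}^{d-1}\lambda_i$ is at most $\norm x$;
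\item $\norm v\le3/2$;
\item if $v_l>0$, then $(w_i)_l\le3/2+\norm v$ for every $i$.
\end{enumerate}
\end{definition}

The coefficient $\lambda$ of the exceptional vector $v$ is not counted in the weight, and it may be very large. However, all terms in \eqref{eq:frame} are nonnegative, so that
\begin{equation}\label{eq:mass}
\lambda\norm v\le\norm x.
\end{equation}

\subsection{Absorbing the exceptional vector}
If the weight is not too small, we can bound the sum of all $d$ coefficients.

\begin{lemma}\label{lem:absorption}
Consider a frame for $x$, with the notation of Definition~\ref{def:frame}, and let $T\ge\norm x$. Assume that
\begin{equation}\label{eq:alternative}
W+\lambda\le T\quad\text{or}\quad W>T/3.
\end{equation}
Then there is a basis $u_1,\ldots,u_d\in[0,9/2]^d$ of $\Lambda$ such that
\[
x=\sum_{i=1}^d\mu_iu_i,\quad \mu_i\ge0,\quad \sum_{i=1}^d\mu_i\le T.
\]
\end{lemma}

\begin{proof}
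If $W+\lambda\le T$, we take the frame itself. Assume that $W+\lambda>T$ and $W>T/3$. For nonnegative integers $n_1,\ldots,n_{d-1}$, the vectors $w_i+n_iv$ and $v$ form a basis of $\Lambda$, and
\[
x=\sum_{i=1}^{d-1}\lambda_i(w_i+n_iv)+\lambda'v,
\qquad \lambda'=\lambda-\sum_{i=1}^{d-1}n_i\lambda_i.
\]
We start with $n_i=0$ for all $i$ and proceed in rounds $r=1,2,\ldots$. In round $r$, we visit $i=1,\ldots,d-1$ in turn. When $i$ is visited, we have $n_i=r-1$ and $\lambda'\ge0$, and we apply the first of the following rules whose hypothesis holds.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $W+\lambda'\le T$, we stop.
\item If $\lambda'\ge\lambda_i$, we increase $n_i$ to $r$ and continue.
\item If $\lambda'<\lambda_i$, we replace the basis vector $v$ by $w_i+rv$ and stop.
\end{enumerate}
In case (c), we still have a basis. The coefficients of $w_i+(r-1)v$ and $w_i+rv$ are $\lambda_i-\lambda'$ and $\lambda'$, and the sum of all coefficients is $W\le\norm x\le T$. A complete round decreases $\lambda'$ by $W>0$. Hence the process stops, and the final coefficients are nonnegative with sum at most $T$.

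It remains to bound the final vectors. Let $r\ge1$ be the last round in which the basis is changed. Rule (a) did not apply at the beginning of this round, when $\lambda'=\lambda-(r-1)W$. This means that
\begin{equation}\label{eq:rounds}
(r-2)W<\lambda-T.
\end{equation}
We claim that $(r+1)\norm v\le3$. For $r=1$, this follows from Definition~\ref{def:frame}~(ii). For $r\ge2$, we combine \eqref{eq:rounds} with $W>T/3$ and obtain $(r+1)T<3\lambda$. By \eqref{eq:mass},
\[
(r+1)\norm v\le\frac{(r+1)T}{\lambda}<3.
\]
This proves the claim.

Each final vector is either $v$ or of the form $w_i+nv$ with $0\le n\le r$. If $v_l=0$, the $l$th coordinate of $w_i+nv$ equals $(w_i)_l\le9/2$. If $v_l>0$, then Definition~\ref{def:frame}~(iii) shows that it is at most
\[
\tfrac32+(r+1)\norm v\le\tfrac92.\qedhere
\]
\end{proof}

\subsection{Lifting bases}\label{subsec:lifting}
Let $\Lambda'\subset\R^{d-1}$ be the image of $\Lambda$ under the projection that forgets the last coordinate. Since $\Lambda/\Z^d$ is finite, $\Lambda'$ is a lattice containing $\Z^{d-1}$. The kernel of $\Lambda\to\Lambda'$ is $\Z\delta e_d$, where $0<\delta\le1$ because $e_d\in\Lambda$. Every $u\in\Lambda'$ has a unique lift $(u,t)\in\Lambda$ with $0\le t<\delta$, which we call its \emph{lowest lift}. Arbitrary lifts of a basis of $\Lambda'$, together with $\delta e_d$, form a basis of $\Lambda$.

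\subsection{The existence of frames}

\begin{proposition}\label{prop:frame}
Every $x\in\R^d_{>0}$ has a frame.
\end{proposition}

\begin{proof}
We use induction on $d$. For $d=1$, the positive generator $v\le1$ of $\Lambda$ is a frame of weight zero.

Let $d\ge2$. After permuting the coordinates, we may assume that $T:=x_d=\norm x$. We write $x=(x',T)$ and use the notation of Section~\ref{subsec:lifting}. By induction, $x'$ has a frame in $\Lambda'$, say
\[
x'=\sum_{i=1}^{d-2}\lambda_iw_i+\lambda v,\qquad W=\sum_{i=1}^{d-2}\lambda_i.
\]
Note that $\norm{x'}\le T$.

\smallskip
\noindent\emph{Case 1: condition \eqref{eq:alternative} holds.}
By Lemma~\ref{lem:absorption}, there is a basis $u_1,\ldots,u_{d-1}\in[0,9/2]^{d-1}$ of $\Lambda'$ with $x'=\sum\mu_iu_i$, $\mu_i\ge0$, and $\sum\mu_i\le T$. Let $\tilde u_i=(u_i,t_i)$ be the lowest lifts. Then $\sum\mu_it_i\le T$, so that all coefficients in
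\[
x=\sum_{i=1}^{d-1}\mu_i\tilde u_i+\frac{T-\sum\mu_it_i}{\delta}\,(\delta e_d)
\]
are nonnegative. We take $\delta e_d$ as the exceptional vector. Conditions (i) and (ii) of Definition~\ref{def:frame} are clear. Condition (iii) concerns only the last coordinate, and it holds because $t_i<1$. Thus $\tilde u_1,\ldots,\tilde u_{d-1},\delta e_d$ is a frame for $x$.

\smallskip
\noindent\emph{Case 2: $W+\lambda>T$ and $W\le T/3$.}
Let $\tilde w_i=(w_i,t_i)$ be the lowest lifts, and put
\[
\tau=T-W,\qquad b=T-\sum_{i=1}^{d-2}\lambda_it_i.
\]
Then we have
\begin{equation}\label{eq:tau}
\tfrac23T\le\tau\le b\le T,\qquad \tau<\lambda.
\end{equation}
We consider the lattice
\[
\Gamma=\{(j,h)\in\Z\times\R\mid(jv,h)\in\Lambda\}=\Z(1,t)+\Z(0,\delta),
\]
where $(v,t)\in\Lambda$ is any lift of $v$. By \eqref{eq:tau}, we can apply Lemma~\ref{lem:plane} to $\Gamma$, $c=(\lambda,b)$, and $\tau$. Let $p,q,\alpha,\beta$ be as in that lemma, and set
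\[
\tilde p=(p_1v,p_2),\qquad \tilde q=(q_1v,q_2).
\]
These two vectors are nonnegative and generate the same group as $(v,t)$ and $\delta e_d$. Hence $\tilde w_1,\ldots,\tilde w_{d-2},\tilde p,\tilde q$ is a basis of $\Lambda$, and
\[
x=\sum_{i=1}^{d-2}\lambda_i\tilde w_i+(\lambda v,b)
=\sum_{i=1}^{d-2}\lambda_i\tilde w_i+\alpha\tilde p+\beta\tilde q.
\]
We check that this basis is a frame with exceptional vector $\tilde q$.

Its weight is $W+\alpha\le W+\tau=T$, which gives (i). By \eqref{eq:mass} and \eqref{eq:tau}, every coordinate of $(\lambda v,b)/\tau$ is at most $T/\tau\le3/2$. Lemma~\ref{lem:plane}~(ii) therefore gives
\[
\norm{\tilde q}\le\tfrac32,\qquad \norm{\tilde p}\le\tfrac32+\norm{\tilde q}\le3.
\]
This proves (ii), and it proves (iii) for $\tilde p$. Since $t_i<1$, all the basis vectors lie in $[0,9/2]^d$, and (iii) holds for the last coordinate of each $\tilde w_i$.

Finally, let $l<d$ and $\tilde q_l>0$. Then $v_l>0$. Since $q_1\ge1$, we have $\norm v\le\norm{\tilde q}$. Condition (iii) for the old frame now gives
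\[
(\tilde w_i)_l=(w_i)_l\le\tfrac32+\norm v\le\tfrac32+\norm{\tilde q}.
\]
Thus (iii) holds for the new frame.
\end{proof}

\section{Covers of simplicial cones}\label{sec:cones}

\begin{proof}[Proof of Theorem~\ref{thm:cone}]
The linear map sending $a_i$ to $e_i$ takes $\sigma$ to $\R^d_{\ge0}$, $\Pi_\sigma$ to $[0,1]^d$, and $\Z^d$ to a lattice $\Lambda\supseteq\Z^d$. By Proposition~\ref{prop:frame}, the $\Lambda$-unimodular cones with generators in $[0,9/2]^d$ cover $\R^d_{>0}$. There are finitely many of them, and they are closed. Hence their union is $\R^d_{\ge0}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:toric}]
We use the notation of \cite{CLS}. We have $X=U_\sigma$ for a $d$-dimensional simplicial cone $\sigma$, and $D_i$ corresponds to the ray generator $a_i$. Let $\sigma=\bigcup_j\sigma_j$ be a cover as in Theorem~\ref{thm:cone}. The inclusions $\sigma_j\subseteq\sigma$ induce birational toric morphisms $f_j:U_{\sigma_j}\simeq\mathbb A^d\to X$. The coefficient of $f_j^*D_i$ along the divisor corresponding to a generator $\sum_lt_la_l$ of $\sigma_j$ is $t_i$. This proves (ii).

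We cut $\sigma$ by the hyperplanes spanned by the facets of all the $\sigma_j$. The result is a fan $\Sigma$ with support $\sigma$, each of whose maximal cones is contained in some $\sigma_j$. The morphism $X_\Sigma\to X$ is proper. Hence a valuation with a center on $X$ has a center on $U_\omega$ for some maximal cone $\omega\in\Sigma$. If $\omega\subseteq\sigma_j$, it also has a center on $U_{\sigma_j}$. This proves (i).
\end{proof}

\section{Covers of Minkowski sums}\label{sec:polytopes}

\subsection{Points near a vertex}
To pass from cones to simplices, we use the bound on the weight of a frame.

\begin{lemma}\label{lem:corner}
Let $\Lambda\supseteq\Z^d$ be a lattice. Every $x\in(0,1]^d$ lies in a $\Lambda$-unimodular simplex contained in $[0,9/2]^d$.
\end{lemma}

\begin{proof}
We take a frame for $x$ as in \eqref{eq:frame} and put $T=1$. If \eqref{eq:alternative} holds, let $u_1,\ldots,u_d$ be the basis given by Lemma~\ref{lem:absorption}. Then $\conv(0,u_1,\ldots,u_d)$ is the required simplex.

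Otherwise, we have $\tau:=1-W\ge2/3$. We put $r=\lfloor\lambda/\tau\rfloor$. The point $(\lambda/\tau)v$ lies on the segment joining $rv$ and $(r+1)v$, and
\[
x=\sum_{i=1}^{d-1}\lambda_iw_i+\tau\cdot\frac\lambda\tau\,v
\]
is a convex combination. Hence $x$ lies in
\[
\conv\bigl(w_1,\ldots,w_{d-1},rv,(r+1)v\bigr).
\]
The edge vectors of this simplex at $rv$ are $v$ and the $w_i-rv$, so that it is $\Lambda$-unimodular. It is contained in $[0,9/2]^d$ because \eqref{eq:mass} gives
\[
(r+1)\norm v\le\frac1\tau+\norm v\le3.\qedhere
\]
\end{proof}

\subsection{Products of simplices}

\begin{proposition}\label{prop:product}
Let $d=d_1+\cdots+d_s$ with $d_i\ge0$, and let $k_i\ge\frac92d_i$ be positive integers. For every lattice $\Lambda\supseteq\Z^d$, the polytope
\[
Q=k_1\Delta_{d_1}\times\cdots\times k_s\Delta_{d_s}\subset\R^d
\]
is a union of $\Lambda$-unimodular simplices.
\end{proposition}

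\begin{proof}
We use induction on $d$, the case $d=0$ being trivial. Since $Q$ contains only finitely many $\Lambda$-unimodular simplices, it is enough to cover an interior point $x$. We denote its coordinates in the $i$th factor by $x_{i,1},\ldots,x_{i,d_i}$ and put
\[
x_{i,0}=k_i-\sum_{j=1}^{d_i}x_{i,j}.
\]
A permutation of the $d_i+1$ functions $x_{i,0},\ldots,x_{i,d_i}$ is induced by an affine automorphism of $\Z^d$. This automorphism preserves $Q$ and takes $\Lambda$ to another lattice containing $\Z^d$. We may therefore assume that $x_{i,0}\ge x_{i,j}$ for all $i$ and $j$.

\smallskip
\noindent\emph{Case 1: $x_{i,j}<1$ for all $i$ and all $j\ge1$.}
Since $k_i\ge\frac92d_i$, we have $[0,9/2]^d\subseteq Q$. The assertion follows from Lemma~\ref{lem:corner}.

\smallskip
\noindent\emph{Case 2: $x_{i,j}\ge1$ for some $i$ and some $j\ge1$.}
We follow the proof of \cite[Lemma~4.1]{OW}. After reordering, we may assume that $(i,j)=(s,d_s)$. Thus $x=(x',x_d)$ with $x_{s,0}\ge x_d\ge1$. It follows that
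\[
x'\in Q':=k_1\Delta_{d_1}\times\cdots\times k_{s-1}\Delta_{d_{s-1}}\times(k_s-2)\Delta_{d_s-1}.
\]
Here $k_s-2>\frac92(d_s-1)\ge0$. Let $\Lambda'$ and $\delta$ be as in Section~\ref{subsec:lifting}. By induction, there is a $\Lambda'$-unimodular simplex $\conv(v_1,\ldots,v_d)\subseteq Q'$ with
\[
x'=\sum_{j=1}^d\alpha_jv_j,\quad\alpha_j\ge0,\quad\sum_{j=1}^d\alpha_j=1.
\]

We consider all choices of lifts $\tilde v_j=(v_j,t_j)\in\Lambda\cap Q$ for which
\[
\gamma:=x_d-\sum_{j=1}^d\alpha_jt_j\ge0.
\]
There are finitely many such choices, and the lowest lifts are one of them. We take one with $\gamma$ minimal.

Let $h$ be the sum of the coordinates of the $s$th factor of $Q$. Then
\[
\sum_{j=1}^d\alpha_jh(\tilde v_j)=h(x)-\gamma\le k_s-1.
\]
Hence there is an index $m$ with $\alpha_m>0$ and $h(\tilde v_m)\le k_s-1$. For this index, $\tilde v_m+\delta e_d$ lies in $Q$. The minimality of $\gamma$ implies $\gamma<\alpha_m\delta$. Therefore,
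\[
x=\sum_{j\ne m}\alpha_j\tilde v_j
+\Bigl(\alpha_m-\frac\gamma\delta\Bigr)\tilde v_m
+\frac\gamma\delta\,(\tilde v_m+\delta e_d)
\]
is a convex combination of $d+1$ points of $\Lambda\cap Q$. Their edge vectors at $\tilde v_m$ consist of $\delta e_d$ and lifts of a basis of $\Lambda'$. Thus they span a $\Lambda$-unimodular simplex.
\end{proof}

\subsection{Reduction to products}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We put $P=k_1P_1+\cdots+k_sP_s$. After translating the $P_i$ by lattice vectors and restricting to the linear span of $P$, we may assume that $P\subset\R^d$ has dimension $d$.

Let $V_i$ be the vertex set of $P_i$. A point $x\in P$ can be written as
\[
x=\sum_{i=1}^sk_i\sum_{p\in V_i}\alpha_{i,p}\,p,
\qquad \alpha_{i,p}\ge0,\quad\sum_{p\in V_i}\alpha_{i,p}=1.
\]
We choose such an expression with the fewest nonzero coefficients. We put $A_i=\{p\in V_i\mid\alpha_{i,p}>0\}$ and fix $p_i\in A_i$. The family
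\begin{equation}\label{eq:family}
p-p_i\quad(1\le i\le s,\ p\in A_i\setminus\{p_i\})
\end{equation}
is linearly independent. Indeed, a linear dependence would give real numbers $\gamma_{i,p}$ for $p\in A_i$, not all zero, with $\sum_p\gamma_{i,p}=0$ for each $i$ and $\sum_{i,p}\gamma_{i,p}\,p=0$. We could then replace $\alpha_{i,p}$ by $\alpha_{i,p}+\varepsilon\gamma_{i,p}/k_i$ and increase $\varepsilon$ until one more coefficient vanishes.

Thus $P$ is the union of the finitely many polytopes
\[
C=k_1\conv(A_1)+\cdots+k_s\conv(A_s)\quad(\varnothing\ne A_i\subseteq V_i)
\]
for which \eqref{eq:family} is linearly independent. Those of dimension $d$ already cover $P$, since their union is closed and dense in $P$.

We fix such a $C$ of dimension $d$ and put $d_i=|A_i|-1\le\dim P_i$. The affine isomorphism
\[
(z_{i,p})\longmapsto\sum_{i=1}^sk_ip_i+\sum_{i=1}^s\ \sum_{p\in A_i\setminus\{p_i\}}z_{i,p}(p-p_i)
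\]
maps $k_1\Delta_{d_1}\times\cdots\times k_s\Delta_{d_s}$ onto $C$. The inverse image of $\Z^d$ is a lattice containing $\Z^d$. By Proposition~\ref{prop:product}, $C$ has a unimodular cover, and hence so does $P$.

A lattice zonotope is a lattice translate of $\sum_ik_i[0,b_i]$, where the $b_i$ are primitive and pairwise nonparallel. The integers $k_i$ are then the lattice lengths of its edges. This gives (i), and (ii) is a special case of (i).
\end{proof}

\begin{remark}\label{rem:sharp}
For $d\ge3$, let $S=\conv(0,e_1,\ldots,e_{d-1},(1,\ldots,1,d))$. The vector $(1,\ldots,1)$ belongs to the Hilbert basis of the cone spanned by $S$ and does not lie in $(d-2)S$ (see the proof of \cite[Lemma~2.1]{OW}). Every unimodular cover of this cone must use it as a generator. Hence $kS$ has no unimodular cover for $1\le k\le d-2$. Consequently, the constant $9/2$ in Theorem~\ref{thm:main} cannot be replaced by a constant smaller than one, and Theorem~\ref{thm:main}~(ii) has no analogue for simplices.
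\end{remark}

\begin{thebibliography}{CLS11}

\bibitem[BG99]{BG99}
W.~Bruns and J.~Gubeladze, \emph{Normality and covering properties of affine semigroups}, J. Reine Angew. Math. \textbf{510} (1999), 161--178.

\bibitem[BG02]{BG02}
W.~Bruns and J.~Gubeladze, \emph{Unimodular covers of multiples of polytopes}, Doc. Math. \textbf{7} (2002), 463--480.

\bibitem[CLS11]{CLS}
D.~A. Cox, J.~B. Little, and H.~K. Schenck, \emph{Toric varieties}, Graduate Studies in Mathematics, vol.~124, American Mathematical Society, Providence, RI, 2011.

\bibitem[CS23]{CS}
G.~Codenotti and F.~Santos, \emph{Unimodular covers of $3$-dimensional parallelepipeds and Cayley sums}, Comb. Theory \textbf{3} (2023), no.~3, Paper No.~2.

\bibitem[Gra26]{Graham}
P.~Graham, \emph{A lattice parallelepiped with no unimodular triangulation}, Hexagon preprint 2611.00855v1, 2026.

\bibitem[Hig]{Higashitani}
A.~Higashitani, \emph{Minkowski sum of polytopes and its normality}, available on arXiv.

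\bibitem[OW26]{OW}
T.~Oertel and N.~Wengiel, \emph{Linear bounds for unimodular covers}, arXiv:2612.29222, 2026.

\bibitem[Seb90]{Sebo}
A.~Seb\H{o}, \emph{Hilbert bases, Carath\'eodory's theorem and combinatorial optimization}, Integer Programming and Combinatorial Optimization (R.~Kannan and W.~R. Pulleyblank, eds.), University of Waterloo Press, 1990, pp.~431--455.

\bibitem[vT07]{vT}
M.~von Thaden, \emph{Unimodular covers and triangulations of lattice polytopes}, Ph.D. thesis, Universit\"at Osnabr\"uck, 2007.

\end{thebibliography}
\end{document}
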